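\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,float}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Tht}{\widetilde{\Theta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\AGM}{\mathrm{AGM}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Optimal One-Pass Algorithms for Counting Joins, Cliques, and Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine the space needed to estimate the size of an arbitrary join in one pass over its relations. If each relation $R_e$ has at most $N_e$ tuples and the join has at least $T$, then it suffices to keep a linear sketch of $R_e$ of size
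\[
\Ot\Big(\min\Big\{N_e,\ \min_{\lambda}\Big(\tfrac1T\prod\nolimits_f N_f^{\lambda_f}\Big)^{1/\lambda_e}\Big\}\Big),
\]
where $\lambda$ ranges over the fractional edge covers of the query. We prove a matching lower bound for each relation, even without deletions.

In a graph with $m$ edges, this shows that one-pass counting of $k$-cliques takes $\Tht(\min\{m,m^{k/2}/T\})$ space for every $k\ge4$. No sublinear one-pass bound in terms of $m$ and $T$ was known. We also settle every cycle length. For four-cycles, the space falls from $\Tht(m)$ to $\Tht(m/\sqrt T)$ as $T$ passes $\Theta(m)$.
\end{abstract}

\section{Introduction}
Estimating the size of a join is a basic task of a query optimizer, and was one of the first applications of linear sketching~\cite{AGMS99}. It includes subgraph counting, since the copies of a pattern $H$ can be found by joining one copy of the edge relation for each edge of $H$. In the one-pass model, tight bounds in terms of the input and output sizes have been known only for a few queries, such as the join of two tables and the triangle.

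In this paper we give such a bound for every join, and for every clique and cycle.

\paragraph{Joins in Streams.}
A join query is a fixed hypergraph $([k],\cE)$ with no isolated vertex. Its vertices are called attributes. The input consists of a set $R_e\subseteq[n]^e$ of at most $N_e$ tuples for each $e\in\cE$, and the answers are
\[
J=\{t\in[n]^k : t_e\in R_e\text{ for all }e\in\cE\}.
\]
Tuples arrive in arbitrary order. In a \emph{turnstile} stream they may also be deleted, and the $R_e$ are the final sets.

The algorithm is given the sizes $N=(N_e)$, a threshold $T\ge1$, and an accuracy $\eps\le1/4$. To \emph{estimate} a count $X$ is to output a number within $\eps\max\{T,X\}$ of $X$ with probability at least $2/3$. This is a $(1\pm\eps)$ approximation whenever $X\ge T$.\footnote{We use $\Ot$ and $\Tht$ to hide factors polynomial in $\log n$ and $1/\eps$. The degree of the polynomial, and all constants, may depend on the query.}

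Alon, Gibbons, Matias, and Szegedy~\cite{AGMS99} showed that for two tables of size $N$ the right bound is $N^2/T$. Their sketch was extended to multi-way joins in~\cite{DGGR02}, with space governed by the product of the self-join sizes of all the relations divided by $T^2$. Later work developed hash-based sampling~\cite{VMZC15,CY17}, optimized it for two tables~\cite{HYPM19}, and proved lower bounds for several kinds of multi-table query~\cite{LW20}. To our knowledge, the complexity of a general join has remained open.

\paragraph{Subgraph Counting in Streams.}
For a graph with $m$ edges and a pattern $H$ of minimum degree at least two, the best general one-pass bound in terms of $m$ and $T$ is $\Ot(m^{|E(H)|}/T^2)$~\cite{MMPS11,KMSS12}. This is tight for triangles and odd cycles~\cite{BFKP16,BC17}. For $K_4$ and larger cliques it is never sublinear.

More passes were known to help. Let $\rho(H)$ be the fractional edge cover number of $H$. Space $\Ot(m^{\rho(H)}/T)$ was achieved for cliques and cycles in two or four passes by~\cite{BC17}, for every $H$ in a constant number of passes by~\cite{AKK19}, and in three passes by Fichtenberger and Peng~\cite{FP22}, who ask whether two suffice.

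Four-cycles behave differently. L\"uderssen, Neumann, and Peng~\cite{LNP26a} recently counted them in three passes and $\Ot(m/\sqrt T)$ space, matching a lower bound of~\cite{MV20}. They point out that a gap remains for one pass. There the known upper bounds are $\Ot(m^4/T^2)$~\cite{MMPS11} and, when $T=\Omega(n^2)$, $\Ot(n)$~\cite{MV20}. Linear space is known to be needed for $T=O(m^{1/3})$~\cite{KMPV19}.

\paragraph{Additional Graph Parameters.}
Better one-pass algorithms exist when the copies of $H$ are promised not to cluster~\cite{KP17,KKP18,LNP26b}. For triangles, Jayaram and Kallaugher~\cite{JK21} obtained the optimal bound in terms of the largest numbers of triangles on a vertex and on an edge. They sample at two different rates, chosen from these parameters so that a triangle survives with probability about $1/T$. Our algorithms also sample at unequal rates, but need no promise about clustering.

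\begin{figure}[t]
\centering
\renewcommand{\arraystretch}{1.4}
\small
\begin{tabular}{|l|l|l|l|}
\hline
Pattern & Previous, one pass & Previous, several passes & This work, one pass (tight)\\
\hline\hline
$K_k$, $k\ge4$ & $m^{k(k-1)/2}/T^2$ \cite{KMSS12} & $m^{k/2}/T$ \cite{BC17,FP22} & $m^{k/2}/T$\\
$C_k$, $k$ odd & $m^k/T^2$ \cite{MMPS11} & $m^{k/2}/T$ \cite{BC17,FP22} & $m^k/T^2$ (known)\\
$C_k$, $k\ge6$ even & $m^k/T^2$ \cite{MMPS11} & $m^{k/2}/T$ \cite{BC17} & $m^{k/2}/T$\\
$C_4$, $T\ll m$ & $m$ & $m/\sqrt T$ \cite{LNP26a} & $m$\\
$C_4$, $T\gg m$ & $m^4/T^2$ \cite{MMPS11} & $m/\sqrt T$ \cite{LNP26a} & $m/\sqrt T$\\
\hline
\end{tabular}
\caption{Space for counting cliques and cycles with constant $\eps$, up to polylogarithmic factors. Every entry is capped at $m$.}
\end{figure}

\paragraph{Our Algorithms.}
A \emph{fractional cover} is a vector $\lambda\ge0$ with $\sum_{e\ni i}\lambda_e\ge1$ for every attribute $i$. Write $N^\lambda=\prod_eN_e^{\lambda_e}$. Atserias, Grohe, and Marx~\cite{AGM08} showed that $|J|$ is at most $\AGM(N)=\min_\lambda N^\lambda$, so we assume $T\le\AGM(N)$.

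Let $s_e\in[1,N_e]$ be the largest factor by which $N_e$ can be divided while keeping the AGM bound at least $T$. That is,
\begin{equation}\label{eq:s}
s_e=\min\Big\{N_e,\ \min_{\lambda:\,\lambda_e>0}\big(N^\lambda/T\big)^{1/\lambda_e}\Big\}.
\end{equation}

\begin{theorem}\label{thm:join}
For every join query, $|J|$ can be estimated in one turnstile pass, from a linear sketch of $\Ot(s_e)$ bits of each relation $R_e$.

Conversely, suppose that $T\le2^{-k}\AGM(N)$, that $n\ge\max_fN_f$, and that $e$ shares an attribute with another relation. Then any summary of $R_e$ from which $|J|$ can be estimated needs $\Omega(s_e)$ bits, even if the other relations are known in full.
\end{theorem}

So for connected queries with at least two relations, the one-pass complexity is $\Tht(\max_es_e)$, with or without deletions.

Our second result specializes this to graphs. A graph is a \emph{core} if it has no homomorphism to a proper subgraph of itself. Cliques and odd cycles are cores. All our lower bounds for graphs are for insertion-only streams with $n\ge2m$, and $c$ denotes a small positive constant.

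\begin{theorem}\label{thm:graph}
Let $H$ have at least two edges and no isolated vertex, and let $s_H=\max_es_e$ for the query $H$ with every $N_e=m$. The number of copies of $H$ can be estimated in one turnstile pass and $\Ot(s_H)$ bits. If $H$ is a core or a cycle of length other than four, then $\Omega(s_H)$ bits are necessary for all $T\le c\,m^{\rho(H)}$. Moreover,
\[
s_H=\begin{cases}
\min\{m,\ m^{k/2}/T\}&\text{if $H=K_k$ with $k\ge4$, or $H=C_k$ with $k$ even,}\\
\min\{m,\ m^{k}/T^2\}&\text{if $H=C_k$ with $k$ odd.}
\end{cases}
\]
\end{theorem}

For cliques on at least four vertices, one pass therefore matches the space of the multi-pass algorithms above.\footnote{A one-pass lower bound of $\Omega(m^k/T^2)$ for $K_k$ is quoted in~\cite{FP22} from~\cite{BC17}. Theorem~\ref{thm:graph} shows that for $k\ge4$ it cannot hold across the whole range of $T$. At $T=m^{(k-1)/2}$ it would give $\Omega(m)$, whereas we use $\Ot(\sqrt m)$ bits.} The four-cycle is a real exception, and needs its own algorithm.

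\begin{theorem}\label{thm:c4}
There is a constant $C$ such that the following holds for $T\le c\,m^2$. If $T\le m/(20\eps)$, then estimating the number of four-cycles in one pass requires $\Omega(m)$ bits. If $T\ge Cm/\eps$, then $\Omega(m/\sqrt T)$ bits are necessary, and $\Ot(m/\sqrt T)$ bits suffice in one turnstile pass.
\end{theorem}

Finally, we answer the question of~\cite{FP22}, apart from the dependence on $\eps$. The answer holds for all joins.

\begin{theorem}\label{thm:two}
For every join query, $|J|$ can be estimated in two turnstile passes and $\Ot(\AGM(N)/T)$ bits. In particular, $\Ot(m^{\rho(H)}/T)$ bits suffice for every pattern $H$.
\end{theorem}

\paragraph{Other Related Work.}
Sampling each coordinate of a tuple at its own rate is also used in reductions from approximate counting to decision~\cite{DLM22,CEV25}. In particular, \cite{CEV25} use rates whose product is about $1/T$. Those reductions query an oracle adaptively, which a single pass does not allow.

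Our estimator for joins is a form of precision sampling, applied along a tree as in~\cite{AKO10,AKO11}, with an order statistic in the style of priority sampling~\cite{DLT07}. Our hard instances combine the product databases of~\cite{AGM08} with the standard reduction from indexing. For simplices in hypergraphs, the space bound of Theorem~\ref{thm:two} was obtained in four passes by~\cite{CH22}.

\section{Overview of the Algorithms}
The algorithm of~\cite{JK21} samples the center of a wedge with probability $p$ and each of its two edges with probability $q$. It then counts the closing edge without storing it. If we move the coin of each edge to its far endpoint, the three vertices of a triangle are sampled at rates $(p,q,q)$. Their product must be about $1/T$, and the way it is split must suit the way the triangles overlap.

For a join, it is natural to give each attribute its own rate, again with product about $1/T$. But we do not know the right split, and different parts of $J$ may need different splits. We therefore use all of them at once. Hash each value $v$ of attribute $i$ to a number $g_i(v)\in(0,1]$. An answer $t$ survives under some split exactly when $\prod_ig_i(t_i)\le1/T$. Call such answers \emph{relevant}.

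Relevant answers are cheap to find. Consider a $4$-clique. The graph has only $m$ edges, so it is unlikely that any edge has a hash product much below $1/m$. If the product over all four vertices is at most $1/T$, then the product over each edge is at most about $m/T$, because the opposite edge cannot contribute more than a factor of $m$. Only about $m^2/T$ edges of the graph have so small a product, and we store them all. For a general join, a fractional cover takes the place of the pair of opposite edges.

Relevant answers also determine the count. Rescaling their number does not work, as a single lucky value can make a great many answers relevant. Instead we arrange $J$ as a tree of prefixes, and estimate the size of each subtree by an order statistic of the estimates for its children. This estimator is defined on all of $J$, which makes it easy to analyze. We then show that deleting the irrelevant answers does not change its value.

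Four-cycles can be counted in less space than the corresponding join, because any two wedges with the same endpoints form another four-cycle. We use this to show that when $T\gg m$, no set of far fewer than $\sqrt T$ edges meets many of the cycles. Almost every cycle can then be sampled at rates that alternate around it, with product $1/\sqrt T$ on each edge.

Lastly, a second pass restores the free closing edge of~\cite{JK21}. The cheap tuples of a relevant answer already determine it, so its expensive tuples need only be checked.

\section{The Join Size Algorithm}
Let $\Lambda$ be the finite set of vertices of the polyhedron of fractional covers. Choose $\ell\ge1$ so that every nonzero coordinate of a point of $\Lambda$ is at least $1/\ell$. For any real sizes $N_e\ge1$ the minimum defining $\AGM(N)$ is attained on $\Lambda$, so we may restrict $\lambda$ to $\Lambda$ in~\eqref{eq:s}. In particular, changing $T$ or the $N_f$ by constant factors changes $s_e$ by a constant factor.

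\subsection{Description of the Algorithm}
Let $\gamma=\eps/(2k)$. Let $q=O(\log n)$ be even, with $2^q\ge160kn^k$. Let $r=\lceil48q/\gamma^2\rceil$, and let $P$ be the least power of two that is at least $2rn$. For each attribute $i$, independently choose a $q$-wise independent hash function
\[
h_i:[n]\times[2r]\to\{1/P,2/P,\dots,1\}
\]
with uniform values. These take $O(q\log P)$ bits to store. Put $g_i(v)=\min_jh_i(v,j)$. For a tuple $u$, let $g(u)$ be the product of $g_i(u_i)$ over its attributes. The \emph{price} of $u\in R_e$ is
\[
c_e(u)=L\,N_e\,g(u),\qquad\text{where }L=10|\cE|\,\big(2r(1+\ln P)\big)^k.
\]
Let $D=(2/\eps)\max_{\lambda\in\Lambda}L^{|\lambda|}$, where $|\lambda|=\sum_e\lambda_e$. Then $L\le D=\Ot(1)$.

For a set $I\subseteq[n]^k$ and a prefix $u\in[n]^i$, we define $Y_I(u)$ recursively. If $i=k$, it is $1$ when $u\in I$ and $0$ otherwise. If $i<k$, then
\[
Y_I(u)=\tfrac12\cdot\text{the $r$-th largest of the numbers }\ \frac{Y_I(u,v)}{h_{i+1}(v,j)},\quad v\in[n],\ j\in[2r].
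\]
We write $Y_I$ for the value at the empty prefix.

\begin{algorithm}[H]
\caption{Join Size Algorithm}\label{alg:join}
\begin{algorithmic}[1]
\Procedure{JoinSize}{$N,T,\eps$}
\State $R'_e\gets\emptyset$ for each $e\in\cE$
\For{each tuple $u$ inserted into a relation $R_e$}
\If{$c_e(u)\le D^\ell s_e$}
\State $R'_e\gets R'_e\cup\{u\}$
\EndIf
\EndFor
\State $J'\gets$ the join of the $R'_e$
\State \textbf{return} $Y_{J'}$
\EndProcedure
\end{algorithmic}
\end{algorithm}

The algorithm gives up if some $R'_e$ exceeds $D^\ell s_e$ tuples. To allow deletions, we hold $R'_e$ in a sparse recovery sketch: a Vandermonde matrix with $2s$ rows over a field of polynomial size recovers any set of at most $s$ tuples, using $O(s\log n)$ bits. The set $J'$ is never written down. We compute $Y_{J'}$ depth first, keeping $r$ numbers at each level.

\subsection{Analysis of the Algorithm}
We begin with the space.

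\begin{lemma}\label{lm:space}
With probability at least $9/10$,
\begin{equation}\label{eq:good}
\sum_{u\in R_e}1/c_e(u)\le1\quad\text{for every }e\in\cE.
\end{equation}
In that case every price is at least $1$, and for every $s$, at most $s$ tuples of $R_e$ have price at most $s$.
\end{lemma}
\begin{proof}
We have $\E[1/g_i(v)]\le\sum_j\E[1/h_i(v,j)]\le2r(1+\ln P)$. The $h_i$ are independent, so the sum in~\eqref{eq:good} has expectation at most $1/(10|\cE|)$. Apply Markov's inequality and a union bound. The two consequences are immediate.
\end{proof}

Next we show that the estimator would be accurate if we could run it on all the answers.

\begin{lemma}\label{lm:acc}
For each fixed $I\subseteq[n]^k$, with probability at least $9/10$ we have $|Y_I-|I||\le\eps|I|$.
\end{lemma}
\begin{proof}
We use the tail bound of~\cite{BR94}. If $q\ge4$ is even and $X$ is a sum of $q$-wise independent variables in $[0,1]$ with mean $\mu$, then
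\[
\Pr[|X-\mu|\ge A]\le8\big((q\mu+q^2)/A^2\big)^{q/2}.
\]
For $\mu\le2r$ and $A=\gamma r/2$, this is at most $8(12q/(\gamma^2r))^{q/2}\le8\cdot2^{-q}$.

Fix a prefix $u$ of length $i<k$, and condition on $h_{i+2},\dots,h_k$. This fixes the numbers $y_v=Y_I(u,v)$. Let $\Sigma$ be their sum. If $\Sigma=0$ then $Y_I(u)=0$. Otherwise, for $z=(1\pm\gamma)\Sigma$, let $X$ count the pairs $(v,j)$ with $h_{i+1}(v,j)\le y_v/(2z)$. Then $Y_I(u)\ge z$ if and only if $X\ge r$. Since $y_v/(2z)\le1$, the mean of $X$ satisfies
\[
r\Sigma/z-1\le r\Sigma/z-2rn/P\le\mu\le r\Sigma/z\le2r.
\]
So $\mu\le r-\gamma r/2$ when $z=(1+\gamma)\Sigma$, and $\mu\ge r+\gamma r/2$ when $z=(1-\gamma)\Sigma$. Hence $Y_I(u)$ is within a factor $1\pm\gamma$ of $\Sigma$, except with probability $16\cdot2^{-q}$.

There are at most $kn^k$ prefixes, so with probability $9/10$ this holds for all of them. By induction, $Y_I$ then lies between $(1-\gamma)^k|I|$ and $(1+\gamma)^k|I|$.
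\end{proof}

The estimator only depends on answers with a small hash product.

\begin{lemma}\label{lm:local}
Let $I'\subseteq I$. Then $Y_{I'}\le Y_I$. If $Y_I>0$ and $I'$ contains every $t\in I$ with $g(t)\le1/Y_I$, then $Y_{I'}=Y_I$.
\end{lemma}
\begin{proof}
The first claim holds because order statistics are monotone. For the second, we prove the following for prefixes $u\in[n]^i$ and all $z>0$, by downward induction on $i$:
\begin{quote}
If $Y_I(u)\ge z$, and $I'$ contains every $t\in I$ that extends $u$ and has $\prod_{l>i}g_l(t_l)\le1/z$, then $Y_{I'}(u)\ge z$.
\end{quote}
If $i=k$, then $u\in I$ and $z\le1$, so $u\in I'$. If $i<k$, there are $r$ pairs $(v,j)$ with $Y_I(u,v)\ge z'$, where $z'=2z\,h_{i+1}(v,j)$. For such a pair, any $t\in I$ that extends $(u,v)$ and has $\prod_{l>i+1}g_l(t_l)\le1/z'$ satisfies
\[
\prod_{l>i}g_l(t_l)\le g_{i+1}(v)/z'\le1/z,
\]
and so lies in $I'$. By induction $Y_{I'}(u,v)\ge z'$ for all $r$ pairs, which gives $Y_{I'}(u)\ge z$. Now take $u$ empty and $z=Y_I$.
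\end{proof}

From now on, an answer $t\in J$ is \emph{relevant} if $g(t)\le2/(\eps T)$.

\begin{lemma}\label{lm:kept}
Every relevant $t$ satisfies, for every $\lambda\in\Lambda$,
\begin{equation}\label{eq:prod}
\prod_ec_e(t_e)^{\lambda_e}\le D\,N^\lambda/T.
\end{equation}
If~\eqref{eq:good} holds, then every relevant $t$ lies in $J'$.
\end{lemma}
\begin{proof}
Since $g_i\le1$ and $\lambda$ is a cover, $\prod_eg(t_e)^{\lambda_e}\le g(t)$. Multiplying by $L^{|\lambda|}N^\lambda$ gives~\eqref{eq:prod}. Under~\eqref{eq:good} all prices are at least $1$, so $c_e(t_e)\le(DN^\lambda/T)^{1/\lambda_e}$ whenever $\lambda_e>0$. Also $c_e(t_e)\le LN_e$. Together these give $c_e(t_e)\le D^\ell s_e$.
\end{proof}

For the lower bound we use the indexing problem. Alice holds $a\in\{0,1\}^B$, Bob holds $j\in[B]$, and Bob must output $a_j$ with probability $2/3$ after one message from Alice. This takes $\Omega(B)$ bits, even with shared randomness~\cite{KNR99}.

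\begin{lemma}\label{lm:index}
Suppose $n\ge\max_fN_f$ and $e$ shares an attribute with another relation. Let $B,x_1,\dots,x_k$ be positive integers with
\[
\prod_ix_i\ge T,\qquad B\prod_{i\in e}x_i\le N_e,\qquad\prod_{i\in f}x_i\le N_f\ \text{ for }f\ne e.
\]
Then a summary of $R_e$ that distinguishes $|J|=0$ from $|J|\ge T$ needs $\Omega(B)$ bits.
\end{lemma}
\begin{proof}
For $i\in e$, choose disjoint sets $X_i^1,\dots,X_i^B\subseteq[n]$ of size $x_i$. For $i\notin e$, let every $X_i^j$ be $[x_i]$. Alice lets $R_e$ be the union of the blocks $\prod_{i\in e}X_i^j$ with $a_j=1$, and sends its summary. Bob sets $R_f=\prod_{i\in f}X_i^j$ for each $f\ne e$, using his own index $j$. The shared attribute forces every answer to use block $j$ of $R_e$. So $J$ is empty if $a_j=0$, and equals $\prod_iX_i^j$ if $a_j=1$.
\end{proof}

These lemmas give our main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:join}]
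With probability at least $4/5$, both~\eqref{eq:good} and the conclusion of Lemma~\ref{lm:acc} for $I=J$ hold. Then no $R'_e$ overflows, and $J'$ contains every relevant answer. If $|J|\ge\eps T$, then $Y_J\ge\eps T/2$, so $Y_{J'}=Y_J$ by Lemma~\ref{lm:local}. If $|J|<\eps T$, then $0\le Y_{J'}\le(1+\eps)|J|$, so the error is less than $\eps T$. The sketch of $R_e$ has $O(D^\ell s_e\log n)=\Ot(s_e)$ bits.

For the converse, let $s=\Omega(s_e)$ be the value of~\eqref{eq:s} at threshold $2^kT$. Let $N'$ be $N$ with $N_e$ divided by $s$, so that $\AGM(N')\ge2^kT$. By linear programming duality, applied to the logarithms, there are reals $y_i\ge1$ with
\begin{equation}\label{eq:dual}
\prod_{i\in f}y_i\le N'_f\ \text{ for all }f,\qquad\prod_iy_i=\AGM(N').
\end{equation}
Apply Lemma~\ref{lm:index} with $x_i=\lfloor y_i\rfloor\ge y_i/2$ and $B=\lfloor s\rfloor$.
\end{proof}

\begin{remark}\label{rem:filter}
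Lemmas~\ref{lm:acc} and~\ref{lm:local} hold for any set of tuples. So the same sketches estimate the number of answers that satisfy a fixed predicate, such as having distinct coordinates: apply the predicate to $J'$ before computing $Y_{J'}$.
\end{remark}

\section{Counting Cliques and Cycles}
\begin{proof}[Proof of Theorem~\ref{thm:graph}]
For the algorithm, let every $R_e$ consist of both orientations of every edge of the input graph. By Remark~\ref{rem:filter} we can estimate the number of answers with distinct coordinates. We then divide by the number of automorphisms of $H$.

Next we compute $s_H$. Cliques and cycles are edge-transitive, so fix $e=\{1,2\}$, and let $s$ be the claimed value. To show $s_e\le s$ we give a cover. To show $s_e\ge s$ we give reals $y_i\ge1$ with $y_1y_2\le m/s$, with $y_iy_j\le m$ on the other edges, and with $\prod_iy_i\ge T$. This suffices by weak duality.
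\begin{itemize}
\item For $K_k$ with $k\ge4$, take $\lambda_e=1$ and cover the other $k-2$ vertices with total weight $(k-2)/2$. Take $y_1=y_2=\sqrt{m/s}$, and $y_i=\sqrt m$ for $i>2$.
\item For odd $C_k$, take $\lambda\equiv1/2$. With $w=\sqrt{m/s}$, take $y=(w,\,w,\,m/w,\,w,\,\dots,\,m/w)$.
\item For even $C_k$, take the perfect matching through $e$, and $y=(m/s,\,1,\,m,\,1,\,\dots,\,m,\,1)$.
\end{itemize}

For the lower bound, take an edge $e$ with $s_e=s_H$. Use the instance from the proof of Theorem~\ref{thm:join}, with all sizes $\lfloor m/|E(H)|\rfloor$. Regard the values of different attributes as different vertices, and the tuples as edges. If $a_j=1$, the graph has at least $T$ copies of $H$. We claim that it has none if $a_j=0$.

Suppose $H$ is a core. Bob's edges form a graph with a homomorphism to $H-e$. Alice's blocks are separate bipartite components, and each maps to any edge of $H-e$. A copy of $H$ would therefore give a homomorphism from $H$ to $H-e$, which is impossible.

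Suppose $H=C_k$ with $k\ge6$ even, and use the vector $y$ listed above in place of~\eqref{eq:dual}, with the same constant-factor changes to $m$ and $T$. Alice's blocks are stars. Bob's graph is a chain of graphs $K_{2,x}$, glued at single vertices, with some pendant edges. Every cycle in it has length four.
\end{proof}

\section{The Four-Cycle Algorithm}
In this section, $J$ is the set of tuples $(t_1,t_2,t_3,t_4)$ of distinct vertices that form a cycle in that order. So $|J|$ is eight times the number of four-cycles. For a set $U\subseteq[4]$ of positions, $d(t_U)$ is the number of tuples in $J$ that agree with $t$ on $U$. We write $\nu(u,v)$ for the number of common neighbors of $u$ and $v$.

Fix a power of two $\sigma$, and assume for now that $|J|\le\sigma^2$. Since $|J|=\sum_{u\ne v}\nu(u,v)(\nu(u,v)-1)$, we have
\begin{equation}\label{eq:codeg}
\sum_{u\ne v}(\nu(u,v)-1)_+^2\le\sigma^2.
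\end{equation}

The alternating rates below, and the plan of giving each cycle one rate by means of heaviness tests, come from~\cite{LNP26a}. Two things are new. Lemma~\ref{lm:heavy} lets us ignore heavy edges altogether, and we arrange the tests so that they can be answered from a single pass.

\subsection{Description of the Algorithm}
Let $K=\lceil(540/\eps)^2\rceil$. A \emph{level} is a number $a\in\{1,2,4,\dots,\sigma\}$. Given $a$, we write $b=\sigma/a$ and $(x_1,x_2,x_3,x_4)=(a,b,a,b)$. An \emph{$a$-sample} consists of four independent sets $S_i=\{v:h_i(v)\le1/x_i\}$, where each $h_i$ is a fresh pairwise independent hash function, uniform on $\{1/\sigma,2/\sigma,\dots,1\}$.

A \emph{completion} of $t_U$ in the sample is a tuple $t'\in J$ with $t'_U=t_U$ and $t'_i\in S_i$ for all $i\notin U$. The expected number of completions is the \emph{load}
\[
\mu_a(t_U)=d(t_U)\Big/\prod_{i\notin U}x_i.
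\]

For each level we draw $O(\log n)$ \emph{pilot} samples. Call the sets $\{1\},\{3\},\{1,3\}$ \emph{odd}, and the sets $\{2\},\{4\},\{2,4\}$ \emph{even}. For each of these six sets, the test of $t_U$ \emph{fires} at level $a$ if $t_U$ has more than $64K^2$ completions in most of the pilot $a$-samples.

Level $a$ is \emph{open} for $t$ if no odd test of $t$ fires at a level $a'\le a$, and no even test fires at a level $a'\ge a$. We \emph{assign} $t$ to its smallest open level, if it has one.

\begin{algorithm}[H]
\caption{Four-Cycle Algorithm}\label{alg:c4}
\begin{algorithmic}[1]
\Procedure{FourCycles}{$\sigma,\eps$}
\State For each level, draw the pilot samples and $M=O(K^2/\eps^2)$ \emph{main} samples
\State Store each edge $uv$ with $h(u)h'(v)\le2/\sigma$ for some two different hash functions $h,h'$
\State $Z\gets0$
\For{each level $a$, main $a$-sample, and $t\in J\cap(S_1\times S_2\times S_3\times S_4)$}
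\If{$t$ is assigned to $a$}
\State $Z\gets Z+\sigma^2/M$
\EndIf
\EndFor
\State \textbf{return} $Z$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Analysis of the Algorithm}
\begin{lemma}\label{lm:c4space}
Algorithm~\ref{alg:c4} can be run in one turnstile pass and $\Ot(1+m/\sigma)$ bits, with failure probability $1/20$.
\end{lemma}
\begin{proof}
There are $\Ot(1)$ hash functions, and each has $\E[1/h(v)]\le1+\ln\sigma$. By Markov's inequality, each edge is stored with probability $\Ot(1/\sigma)$. As before, we use a sparse recovery sketch, of $20$ times the expected size.

It remains to check that the stored edges suffice. Let $t$ lie in a main $a$-sample. Its own edges have hash product at most $1/\sigma$. It is assigned to $a$ exactly when $a$ is open and either $a=1$ or an even test fires at $a/2$. So we only need its odd tests at levels $a'\le a$, and its even tests at levels $a'\ge a/2$.

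Let $b'=\sigma/a'$. In the first case, $t_1$ and $t_3$ have hash values at most $1/a\le1/a'$. In the second, $t_2$ and $t_4$ have hash values at most $1/b\le2/b'$. In both cases, every edge of a completion in a pilot $a'$-sample has hash product at most $2/\sigma$, and so is stored.
\end{proof}

The next lemma is the reason for the threshold at $T=\Theta(m/\eps)$.

\begin{lemma}\label{lm:heavy}
Let $F$ be a set of at most $\eta\sigma$ edges, where $\eta\le1$. Then at most $8m+20\sqrt\eta\,\sigma^2$ tuples of $J$ use an edge of $F$.
\end{lemma}
\begin{proof}
By symmetry, it suffices to count the tuples $(u,v,x,y)\in J$ with $uv\in F$ and multiply by four. Let $\phi(u)$ be the degree of $u$ in $F$, so that $\sum_u\phi(u)\le2\eta\sigma$. For each non-isolated vertex $y$, let $y^*$ be a member of its neighborhood $\Gamma(y)$ that maximizes $\phi$.

A tuple with $u=y^*$ and $v=x^*$ is determined by $(x,y)$, so there are at most $2m$ of these. By reflection, there are as many tuples with $v\ne x^*$ as with $u\ne y^*$. We count the latter.

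Let $w(v,y)$ be the number of $u\in\Gamma(y)\setminus\{y^*\}$ with $uv\in F$. Given $u,v,y$, there are at most $\nu(v,y)-1$ choices of $x$. By Cauchy--Schwarz and~\eqref{eq:codeg}, the count is at most
\[
\sum_{v\ne y}w(v,y)\,(\nu(v,y)-1)_+\le\sigma\Big(\sum_{v,y}w(v,y)^2\Big)^{1/2}.
\]
For a fixed $y$,
\[
\sum_vw(v,y)^2\le\sum_{u,u'\in\Gamma(y)\setminus\{y^*\}}\min\{\phi(u),\phi(u')\}\le\sum_{\substack{u,u'\in\Gamma(y)\\u\ne u'}}\min\{\phi(u),\phi(u')\},
\]
where the second step replaces each diagonal term $(u,u)$ by the equal term $(u,y^*)$. Now sum over $y$, and use $\nu\le1+(\nu-1)_+$, Cauchy--Schwarz, and~\eqref{eq:codeg}:
\[
\sum_{v,y}w(v,y)^2\le\sum_{u\ne u'}\nu(u,u')\sqrt{\phi(u)\phi(u')}\le\Big(\sum_u\sqrt{\phi(u)}\Big)^2+\sigma\sum_u\phi(u).
\]
As $\phi$ is an integer, $\sqrt\phi\le\phi$, and the right side is at most $6\eta\sigma^2$. The total is at most $4(2m+2\sqrt{6\eta}\,\sigma^2)$.
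\end{proof}

For a vertex $v$, write $d(v)$ for the number of tuples of $J$ with $v$ in a given position. This does not depend on the position. An edge $uv$ is \emph{heavy} if it lies in more than $K\sigma$ four-cycles, or if $d(u)d(v)>K\sigma^3$. A tuple $t\in J$ is \emph{typical} if it has no heavy edge and
\begin{equation}\label{eq:typ}
d(t_U)\,d(t_{[4]\setminus U})\le K\sigma^2\quad\text{for all }\emptyset\ne U\subsetneq[4].
\end{equation}

\begin{lemma}\label{lm:typ}
At most $8m+\eps\sigma^2/20$ tuples of $J$ are not typical. For every typical $t$, there is a level at which all six odd and even loads of $t$ are at most $16K^2$.
\end{lemma}
\begin{proof}
Summed over ordered pairs $(u,v)$, the number of four-cycles on $uv$ totals $|J|$, and $d(u)d(v)$ totals $|J|^2$. So there are at most $\sigma/K$ heavy edges, and Lemma~\ref{lm:heavy} applies with $\eta=1/K$. A tuple is determined by its restrictions to $U$ and to the complement, so the left side of~\eqref{eq:typ} sums over $t\in J$ to at most $|J|^2$. Each of the seven bipartitions thus excludes at most $\sigma^2/K$ tuples. In all, at most $8m+27\sigma^2/\sqrt K$ tuples are not typical.

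Let $t$ be typical, and put $\alpha_U=(\sigma^2/d(t_U))^{1/|U|}\ge1$. The load of $t_U$ is $(a/\alpha_U)^{|U|}$ for odd $U$, and $(b/\alpha_U)^{|U|}$ for even $U$. We claim that $\alpha_U\alpha_{U'}\ge\sigma/(2K)$ whenever $U$ is odd and $U'$ is even.
\begin{itemize}
\item If both are singletons, the two vertices form an edge of $t$, and the claim holds because it is not heavy.
\item If both are pairs, the claim follows from~\eqref{eq:typ}.
\item Otherwise, by symmetry, $U=\{1\}$ and $U'=\{2,4\}$. Let $\nu=\nu(t_2,t_4)\ge2$. Then $\sqrt{d(t_{U'})}\le\nu\le2(\nu-1)=2d(t_{\{2,3,4\}})$, and the claim again follows from~\eqref{eq:typ}.
\end{itemize}
Let $\alpha$ and $\alpha'$ be the least values of $\alpha_U$ over odd and even $U$, and take the largest level $a\le\alpha$. Either $a=\sigma$ and $b=1\le\alpha'$, or $b<2\sigma/\alpha\le4K\alpha'$. In both cases all six loads are at most $16K^2$.
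\end{proof}

We use one variance bound for both the tests and the estimate.

\begin{lemma}\label{lm:var}
Let $I\subseteq J$ be a set of tuples that agree on a possibly empty set $U$, and let $X$ count those with $t_i\in S_i$ for all $i\notin U$, in an $a$-sample. Suppose that for each $U'\supsetneq U$ and $t\in I$, at most $w\prod_{i\notin U'}x_i$ tuples of $I$ agree with $t$ on $U'$. Then $\Var X\le15w\E X$. In particular, if $\E X\ge240w$, then $X>\E X/2$ with probability at least $3/4$.
\end{lemma}
\begin{proof}
Tuples that agree only on $U$ are counted independently. If $t$ and $t'$ agree exactly on $U'\supsetneq U$, then given that $t$ is counted, $t'$ is counted with probability $\prod_{i\notin U'}1/x_i$. So each of the at most $15$ sets $U'$ contributes at most $w\E X$ to the variance. The last claim is Chebyshev's inequality.
\end{proof}

\begin{lemma}\label{lm:c4acc}
If $|J|\le\sigma^2$, then with probability at least $4/5$ the algorithm returns $Z$ with $|Z-|J||\le2\eps\sigma^2+160m$.
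\end{lemma}
\begin{proof}
Call $t$ \emph{$a$-balanced} if it is typical, $\nu(t_1,t_3)\le16Kb$, and $\nu(t_2,t_4)\le16Ka$. Put $w=256K^2$. For such $t$ we have $\mu_a(t_U)\le w$ whenever $|U|\ge2$. Indeed, the load is at most $K$ for an edge, $(16K)^2$ for a diagonal, $16K$ for a triple, and $1$ for the whole tuple.

We claim that with probability $19/20$ the pilots have the following three properties.
\begin{enumerate}
\item No test with load at most $16K^2$ fires.
\item The test of $(t_1,t_3)$ fires at level $a$ if $\nu(t_1,t_3)>16Kb$. The test of $(t_2,t_4)$ fires if $\nu(t_2,t_4)>16Ka$.
\item The test of a vertex $v$ in position $i$ fires at level $a$ if more than $240w\prod_{j\ne i}x_j$ of the $a$-balanced tuples have $t_i=v$.
\end{enumerate}
There are polynomially many tests, so by a Chernoff bound it suffices that each single pilot votes correctly with probability $3/4$. For the first property this is Markov's inequality. For the second, apply Lemma~\ref{lm:var} to all tuples with the given diagonal, with parameter $\nu/b>16K\ge480$. Here $\E X\ge(\nu/b)^2/2\ge240\nu/b$ and $\E X/2>64K^2$. The other diagonal is symmetric. For the third, apply Lemma~\ref{lm:var} with parameter $w$ to the $a$-balanced tuples with $t_i=v$.

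Fix pilots with these properties. Odd loads increase with the level and even loads decrease. So by Lemma~\ref{lm:typ} and the first property, every typical tuple has an open level and is assigned.

Let $J_a$ be the set of typical tuples assigned to $a$. By the second property they are all $a$-balanced. By the third, $J_a$ satisfies the hypothesis of Lemma~\ref{lm:var} with $U=\emptyset$ and parameter $240w$. A tuple lies in an $a$-sample with probability $1/\sigma^2$. So the typical tuples contribute to $Z$ a variable whose mean is their number, and whose variance is at most
\[
\frac{\sigma^4}{M}\sum_a3600\,w\,\frac{|J_a|}{\sigma^2}\le\frac{3600\,w\,\sigma^4}{M}.
\]
For a suitable $M=O(K^2/\eps^2)$, it is within $\eps\sigma^2$ of its mean with probability $19/20$.

Every other tuple is assigned to at most one level, so its expected contribution is at most $1$. By Lemma~\ref{lm:typ} and Markov's inequality, with probability $19/20$ these tuples contribute between $0$ and $160m+\eps\sigma^2$ in total. Their number lies in the same range. Adding the two errors, and the failure probability of Lemma~\ref{lm:c4space}, completes the proof.
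\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:c4}]
Suppose $T\ge Cm/\eps$ for a large enough $C$. Run Algorithm~\ref{alg:c4} with accuracy $\eps/128$ for every power of four $\sigma^2$ from the first that is at least $T$ to the first that is at least $n^4$. For each, take the median $Z_\sigma$ of $O(\log n)$ copies. This uses $\Ot(m/\sqrt T)$ bits. With probability $2/3$, we have $|Z_\sigma-|J||\le\eps\sigma^2/32$ for every guess with $\sigma^2\ge|J|$.

Scan the guesses downward. Stop at the first with $Z_\sigma>\sigma^2/8$, or at the last one, and output $Z_\sigma/8$. The bound $|J|\le\sigma^2$ holds at the start and is maintained, because $Z_\sigma\le\sigma^2/8$ implies $|J|\le\sigma^2/4$. When we stop, either $\sigma^2\le16|J|$ or $\sigma^2<4T$. So the error is at most $\eps\max\{T,|J|/8\}$.

Both lower bounds are reductions from indexing. If $T\le m/(20\eps)$, Alice encodes her bits as a subset of a matching with $\lfloor m/2\rfloor$ edges. Bob joins the endpoints of the $j$-th edge by $\lceil3\eps T\rceil$ disjoint paths of length three. For large $m$ this uses at most $m$ edges in all. The number of four-cycles is $a_j\lceil3\eps T\rceil$, so an estimate reveals $a_j$.

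The bound $\Omega(m/\sqrt T)$ is due to~\cite{MV20}. For one pass, Alice encodes $\Omega(m/\sqrt T)$ bits by the presence or absence of disjoint stars with $\lceil2\sqrt T\rceil$ leaves. Bob joins a new vertex to the leaves of the $j$-th star, which creates either no four-cycles or at least $T$.
\end{proof}

\section{Adding a Second Pass}
We return to general joins, and use Friedgut's inequality~\cite{Fri04}: for any fractional cover $\lambda$ and nonnegative functions $w_e$ on $[n]^e$,
\[
\sum_{t\in[n]^k}\ \prod_{e:\lambda_e>0}w_e(t_e)^{\lambda_e}\le\prod_{e:\lambda_e>0}\Big(\sum_uw_e(u)\Big)^{\lambda_e}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Fix $\lambda\in\Lambda$ with $N^\lambda=\AGM(N)$, and let $S=D\cdot\AGM(N)/T>1$. Assume~\eqref{eq:good}. In the first pass, store every tuple of price at most $S$. There are at most $S$ in each relation.

For $\cB\subseteq\cE$, let $\beta=\sum_{e\in\cB}\lambda_e$. If $\beta<1$, then the weights $\lambda'_e=\lambda_e/(1-\beta)$ on the relations outside $\cB$ form a fractional cover. Call $t\in[n]^k$ a \emph{candidate} if, for some $\cB$ with $\beta<1$, the tuple $t_e$ is stored for every $e\notin\cB$ and
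\[
\prod_{e\notin\cB}c_e(t_e)^{\lambda'_e}\le S.
\]
Apply Friedgut's inequality to $\lambda'$, with $w_e=1/c_e$ on stored tuples and $0$ elsewhere. The right side is at most $1$, and each candidate for $\cB$ contributes at least $1/S$ to the left. So there are at most $2^{|\cE|}S$ candidates.

Every relevant answer $t$ is a candidate. To see this, take $\cB=\{e:c_e(t_e)>S\}$. By~\eqref{eq:prod}, $\prod_ec_e(t_e)^{\lambda_e}\le S$, and all prices are at least $1$. This forces $\beta<1$ and $\prod_{e\notin\cB}c_e(t_e)^{\lambda_e}\le S^{1-\beta}$, as required.

In the second pass, keep a counter for each projection of each candidate, and so find the set $J'$ of candidates that are answers. It contains every relevant answer, so $Y_{J'}$ estimates $|J|$ exactly as in the proof of Theorem~\ref{thm:join}. The bound for patterns follows from Remark~\ref{rem:filter}.
\end{proof}

\section{Conclusion}
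We have determined the one-pass complexity of join size estimation in terms of the sizes of the relations and of the output. The same holds for counting cliques and cycles, apart from a constant-factor window of $T$ around the four-cycle threshold.

Our bounds are tight up to factors polynomial in $\log n$ and $1/\eps$, whose degree grows with the query. The best dependence on $\eps$ remains open. In particular, we do not know whether Theorem~\ref{thm:two} holds with the factor $\eps^{-2}$ of~\cite{FP22} for every join. Our lower bounds also use a large domain, and do not address inputs that are promised to be dense.

It also remains to classify the patterns that are neither cores nor cycles. Theorem~\ref{thm:graph} gives an upper bound for them, but the four-cycle shows that it need not be tight. Which other patterns have a threshold at which their one-pass complexity suddenly drops?

\end{document}
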